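\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}{Example}
\newcommand{\M}{\mathcal M}
\newcommand{\Sp}{\mathcal S}
\newcommand{\A}{\mathcal A}
\newcommand{\Pt}{\mathcal P}
\newcommand{\K}{\mathcal K}
\newcommand{\B}{\mathcal B}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\supp}{\mathop{\mathrm{sup}^+}}
\begin{document}

\title{A product $H_1$-BMO duality theory for commuting semigroups of operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider $n$ commuting symmetric Markov semigroups on a semifinite von Neumann algebra, and define $H_1$ by the $n$-parameter Littlewood-Paley function of their Poisson semigroups. We prove that the dual of $H_1$ is a BMO space given by a Carleson condition of Chang-Fefferman type. On measure spaces we also prove that $H_1$ is characterized by the $n$-parameter radial maximal function. The constants depend only on $n$. No curvature condition, kernel estimate, metric or tensor product structure is assumed. The duality seems to be new even for operator-valued functions on $\R\times\R$.
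\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

For $1<p<\infty$, Stein's Littlewood-Paley theory [St70] applies to every symmetric Markov semigroup, with constants independent of the underlying space. At $p=1$ one would like to have the two theorems of Fefferman and Stein [FS72] in the same generality: the dual of $H_1$ is BMO, and square functions and maximal functions define the same $H_1$. Duong/Yan [DY05] and Hofmann/Mayboroda [HM09] obtained the duality for operators with off-diagonal estimates. Mei [M08], [M12] looked for a theory which uses the semigroup alone, and so makes sense on von Neumann algebras. In [M12] he proved such a duality under the condition $\Gamma_2\geq0$ and two regularity assumptions. Earlier noncommutative dualities are due to Pisier/Xu [PX97] for martingales and to Mei [M07] for operator-valued functions. See [JM12] for semigroup BMO spaces.

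All these results have one parameter. Stein's inequalities pass to several commuting semigroups by iteration, but the endpoint theory does not. Carleson [C74] showed that a condition on rectangles does not describe the dual of $H_1$ of the bidisc. Chang and Fefferman [CF80] found the correct condition, which involves all open sets (see [B79] for the dyadic case). The maximal characterization is due to Gundy and Stein [GS79]; see also [Me85]. There are extensions to operators with heat kernel bounds on products of doubling spaces [CDLWY] and to regular martingales [Br81], [Re25]. Rzeszut [Rz25] bounded the maximal function by the square function for general two-parameter martingales under the commutation condition (F4). We know of no noncommutative Chang-Fefferman theorem.

This article develops the product theory with no assumption beyond commutation. Let $(\M,\tau)$ be a semifinite von Neumann algebra. Let $T^1,\dots,T^n$ be commuting standard semigroups on $\M$ (Definition \ref{standard}), and let $P^1,\dots,P^n$ be their subordinated Poisson semigroups. For $t\in\R_+^n=(0,\infty)^n$ set
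\[
P_t=\prod_{i=1}^nP^i_{t_i},\qquad Q_t=\prod_{i=1}^nt_i\frac{\partial P^i_{t_i}}{\partial t_i},\qquad \frac{dt}t=\prod_{i=1}^n\frac{dt_i}{t_i}.
\]
With $|x|^2=x^*x$, we define
\begin{align*}
\|f\|_{H_1(\Pt)}&=\|G(f)\|_1,\qquad G(f)=\Big(\int_{\R_+^n}|Q_tf|^2\frac{dt}t\Big)^{\frac12},\\
\|\varphi\|_{\BMO(\Pt)}^2&=\sup\int_{\R_+^n}\tau\big(|Q_t\varphi|^2\,P_tg_t\big)\frac{dt}t.
\end{align*}
The supremum is over the families $g_t\geq0$ for which there is a single $Z$ with
\[
P_tg_t\leq Z\ \text{ for all }t,\qquad \tau Z\leq1.
\]
Here $Z$ replaces the open set of Chang and Fefferman, and $P_tg_t$ replaces the rectangles of size $t$ inside it. Section 1.3 gives the precise definitions.

\begin{theorem}\label{A}
For any $n$ commuting standard semigroups on a semifinite von Neumann algebra, $H_1(\Pt)^*=\BMO(\Pt)$, and
\[
c_n^{-1}\|\varphi\|_{\BMO(\Pt)}\leq\sup_{\|G(f)\|_1\leq1}|\langle f,\varphi\rangle|\leq c_n\|\varphi\|_{\BMO(\Pt)},
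\]
where $c_n$ depends only on $n$.
\end{theorem}

This is the column version. The row version follows by taking adjoints.

Now let $\M=L_\infty(\Omega,\mu)$ with $\mu$ sigma-finite, and put $N(f)=\sup_{t\in\R_+^n}|P_tf|$. For $I\subset[n]=\{1,\dots,n\}$, let $G_I$ be the square function of the semigroups $T^i$, $i\in I$. We set $G_\emptyset(f)=|f|$.

\begin{theorem}\label{B}
For any $n$ commuting standard semigroups on $L_\infty(\Omega,\mu)$ and any $f\in L_1$,
\[
\|N(f)\|_1\simeq\sum_{I\subset[n]}\|G_I(f)\|_1.
\]
If $\|P^i_sf\|_1\to0$ as $s\to\infty$ for each $i$, then $\|N(f)\|_1\simeq\|G(f)\|_1$. The constants depend only on $n$.
\end{theorem}

The main interest of both theorems is the case $n\geq2$. The classical proofs enlarge a level set by means of the strong maximal function and localize to the enlarged set. This is not available for general semigroups, and we replace it by two different arguments.

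Theorem \ref{A} rests on a noncommutative maximal inequality in $L_1$ with a small constant (Proposition \ref{key}), which can be applied in one parameter after another. Its proof uses truncated square functions as weights, an idea we take from [FS72], [PX97] and [M12].

Theorem \ref{B} rests on convexity. Suppose that $\|G(f)\|_1$ is much larger than all the norms $\|G_I(f)\|_1$ with fewer parameters. We show that, at the points which carry $G(f)$, the function $t\mapsto P_tf$ then behaves like a product of $n$ functions of one variable. For such a product the maximal function cannot be small.

Section 1 collects preliminaries. Sections 2 and 3 prove the two theorems and are independent of each other. We do not prove a noncommutative version of Theorem \ref{B}.

\section{Preliminaries}

We write $a\lesssim b$ if $a\leq cb$ with $c$ depending at most on $n$, for numbers and for positive operators. Put $\Sp=L_1(\M)\cap\M$.

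\subsection{Semigroups of operators}

\begin{definition}\label{standard}
A semigroup $(T_r)_{r\geq0}$ on $\M$ is \emph{standard} if it is pointwise weak$^*$ continuous, each $T_r$ is normal, unital and completely positive, and $\tau(xT_ry)=\tau(yT_rx)$ for $x,y\in\M_+$.
\end{definition}

Such a semigroup preserves $\tau$ and is strongly continuous on $L_1$. If $L$ is its generator, the Poisson semigroup is
\[
P_t=e^{-t\sqrt{-L}}=\int_0^\infty p_t(r)T_r\,dr,\qquad p_t(r)=\frac{t}{2\sqrt\pi}\,r^{-\frac32}e^{-\frac{t^2}{4r}}.
\]
It is smooth in norm for $t>0$, and $(\partial_t^2+L)P_t=0$. The formula for $p_t$ gives
\begin{gather}
p_s\leq\frac st\,p_t\quad\text{and hence}\quad P_s\leq\frac st\,P_t\qquad(0<t\leq s),\label{mono}\\
|t^j\partial_t^jp_t|\lesssim p_{t/2},\qquad|\partial_t^jp_t(r)|\lesssim r^{-1-\frac j2}e^{-\frac{t^2}{8r}}\qquad(j=1,2).\label{kernel}
\end{gather}
We often use (\ref{mono}) without mention. With $n$ parameters, $T_r$ and $p_t(r)$ denote the products of the $T^i_{r_i}$ and of the $p_{t_i}(r_i)$.

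\subsection{Operator weights}

For $C,w\in L_1^+$ and $x\in L_2$ we write
\[
\tau(Cw^{-1})=\sup_{\varepsilon>0}\tau\big(C(w+\varepsilon)^{-1}\big),\qquad q(x,w)=\tau(|x|^2w^{-1}).
\]
The first expression is additive in $C$ and decreasing in $w$, and $q(\cdot,w)^{1/2}$ satisfies the triangle inequality. If $q(x,w)<\infty$, the spectral theorem gives $x=zw^{1/2}$ with $\|z\|_2^2=q(x,w)$. Hence, for $b\in\M$,
\begin{equation}\label{CS}
|\tau(xb^*)|^2\leq q(x,w)\,\tau(|b|^2w),\qquad\|x\|_1^2\leq q(x,w)\,\tau w.
\end{equation}
Also $q(x,|x|)\leq\|x\|_1$, and $q(bx,w)\leq c\,\tau(|b|^2x)$ if $0\leq x\leq cw$. For $x\in\Sp_+$, $\nu\in\M_+$ and $\lambda>0$, (\ref{CS}) implies
\begin{equation}\label{lower}
\tau(x\nu x\,w^{-1})\geq2\lambda\,\tau(\nu x)-\lambda^2\tau(\nu w).
\end{equation}

If $w\in\M_+$ is invertible, the matrix $\left(\begin{smallmatrix}xw^{-1}x^*&x\\x^*&w\end{smallmatrix}\right)$ is positive. Applying $P_t$ gives the Schwarz inequality of [LR74],
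\begin{equation}\label{LR}
(P_tx)(P_tw)^{-1}(P_tx)^*\leq P_t(xw^{-1}x^*).
\end{equation}
We may also apply $T_r$, multiply the off-diagonal entries by a real number of modulus at most one, and integrate against $p_t(r)$. For real $k$, $x\in\Sp$ and $w\in\Sp_+$ this gives
\begin{equation}\label{contr}
q\Big(\int k(r)T_rx\,dr,\ P_tw\Big)\leq c^2q(x,w)\qquad\text{if }|k|\leq c\,p_t.
\end{equation}

We need three more facts.

(a) If $A,B\in\Sp_+$ and $B^2\leq A^2$, then
\begin{equation}\label{diff}
\tau(A-B)=\tau\big((A^2-B^2)(A+B)^{-1}\big).
\end{equation}
Indeed, $A^2-B^2$ is the symmetrized product of $A-B$ and $A+B$. We also use the standard inequality $\tau(A^2+B^2)^{1/2}\leq\tau A+\tau B$, valid for all $A,B\in\Sp_+$.

(b) The \emph{parallel sum} $v:w$ of $v,w\in\Sp_+$ is the decreasing limit of $((v+\varepsilon)^{-1}+(w+\varepsilon)^{-1})^{-1}$ as $\varepsilon\to0$. Thus $v:w\leq v$, $v:w\leq w$, and $q(x,v:w)\leq q(x,v)+q(x,w)$. Moreover (see [AT75]),
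\begin{equation}\label{par}
\begin{gathered}
v:w=v-\lim_{\varepsilon\to0}v(v+w+\varepsilon)^{-1}v,\\
\langle(v:w)\xi,\xi\rangle=\inf_{\xi=\xi_1+\xi_2}\big(\langle v\xi_1,\xi_1\rangle+\langle w\xi_2,\xi_2\rangle\big).
\end{gathered}
\end{equation}

(c) For a finite family $x_\alpha\in\Sp_+$, the maximal norm is
\[
\|\supp_\alpha x_\alpha\|_1=\inf\{\tau Z:\ x_\alpha\leq Z\text{ for all }\alpha\}.
\]
It equals the supremum of $\sum\tau(\beta_\alpha x_\alpha)$ over $\beta_\alpha\in\M_+$ with $\sum\beta_\alpha\leq1$ (see [J02], [JX07]). In the infimum we may take $Z\in\Sp_+$. To see this, put $Z'=\min(Z,\lambda)$ with $\lambda$ large, and replace $Z$ by $Z'+\sum(x_\alpha-Z')_+$.

\subsection{$H_1$ and BMO spaces associated with commuting semigroups}

Let $\D=(2^{\mathbb Z})^n$. For $t\in\R_+^n$ put $R_t=\prod[t_i,2t_i)$ and
\[
b_t(f)=\Big(\int_{R_t}|Q_uf|^2\frac{du}u\Big)^{\frac12}.
\]
Since $Q_uQ_s=\prod u_is_i\,\partial^2P^i_{u_i+s_i}$, (\ref{kernel}) and (\ref{contr}) give
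\begin{equation}\label{QQ}
q\big(Q_uQ_sx,\,P_{(u+s)/2}w\big)^{\frac12}\lesssim\prod_i\frac{u_is_i}{(u_i+s_i)^2}\ q(x,w)^{\frac12}.
\end{equation}
Take $w=|x|$ and use (\ref{CS}) on each box with the weight $P_{(t+s)/2}|x|$. We get
\begin{equation}\label{test}
\|G(Q_sx)\|_1\leq\sum_{t\in\D}\|b_t(Q_sx)\|_1\lesssim\|x\|_1.
\end{equation}
Similarly, from $Q_v=\prod(v_i/u_i)\,P_{v-u}Q_u$ we get
\begin{equation}\label{shift}
q(Q_vf,P_sw)\lesssim q(Q_uf,w)\quad\text{if }s_i+u_i\leq v_i\leq16\min(s_i,u_i)\text{ for all }i.
\end{equation}

Let $\A$ be the linear span of the elements $Q_sx$, with $x\in\Sp$ and $s\in\R^n_+$. The space $H_1(\Pt)$ is the completion of $\A$ for the norm $\|G(f)\|_1$.

A \emph{distribution} is a linear functional $f\mapsto\langle f,\varphi\rangle$ on $\A$ such that $x\mapsto\langle Q_tx,\varphi\rangle$ is $L_1$-bounded for each $t$. We then define $Q_t\varphi\in\M$ by
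\[
\langle Q_tx,\varphi\rangle=\tau\big(x(Q_t\varphi)^*\big).
\]
Every $\varphi\in\M$ is a distribution, with $\langle f,\varphi\rangle=\tau(f\varphi^*)$. By (\ref{test}), so is every element of $H_1(\Pt)^*$.

The space $\BMO(\Pt)$ consists of the distributions whose norm, as defined in the introduction, is finite. In that definition $t\mapsto g_t$ runs over $\Sp_+$-valued step functions with compact support in $\R_+^n$.

\section{Proof of Theorem 0.1}

Up to the end of the proof of Proposition \ref{key} we work with one semigroup. We write $\av_\ell$ for the average over $r\in[\ell/2,\ell]$.

A \emph{block of length $\ell$} is a finite sum of functions of the form
\[
C(r)=\frac1\ell\,1_{[0,\ell]}(r)\,(P_rx)(P_{u-r}\beta)(P_rx),\qquad x\in\Sp_+,\ \beta\in\M_+,\ u\geq\ell.
\]
We call $(x,\beta,u)$ the \emph{data} of such a term. If $C$ is a finite sum of blocks, its truncated square function is
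\[
Z(t)=\Big(\int_t^\infty C(r)\,dr\Big)^{\frac12}.
\]
Adding a block of length $\ell$ does not change $Z(t)$ for $t\geq\ell$.

Suppose that $w\in L_1^+$ satisfies $P_rx\leq(\ell/r)^{1/2}w$ for $0<r\leq\ell$, for every term of $C$. Note that $\tau(P_{u-r}\beta\cdot P_rx)=\tau(\beta P_ux)$. So (\ref{CS}) gives
\begin{equation}\label{size}
(\tau Z(0))^2\leq2\,\tau w\sum\tau(\beta P_ux),
\end{equation}
where the sum is over all terms. For a single term we can take $w=2\sum_{j\geq0}2^{-j/2}P_{2^{-j-1}\ell}\,x$, which gives
\begin{equation}\label{single}
\tau Z(0)\lesssim\|\beta\|^{\frac12}\tau x.
\end{equation}
In particular $Z(t)$ always belongs to $\Sp_+$.

The first lemma says that $Z(t)$ is almost invariant wherever its trace varies little.

\begin{lemma}\label{smooth}
Let $t\geq0$, $\ell>0$, $0<\eta\leq1$ and $\Delta=\tau(Z(t)-Z(t+\ell))$. There is $E\in\Sp_+$ with $\tau E\lesssim\eta^{-2}\Delta$ such that
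\[
(1-\eta)Z(t)-E\leq P_rZ(t)\leq(1+\eta)Z(t)+E\qquad(\ell/2\leq r\leq\ell).
\]
\end{lemma}

\begin{proof}
Let $0<a\leq\ell$ and let $w\in\M_+$ be invertible. By (\ref{LR}) and the symmetry of $P_a$,
\[
\tau\big(C(r+a)(P_aw)^{-1}\big)\leq\tau\big(C(r)w^{-1}\big).
\]
Integrate over $r\geq t$ with $w=Z(t)+\varepsilon$. Writing $X=P_aZ(t)$, we get $q(Z(t+a),X)\leq\tau Z(t)$. So $Z(t+a)=zX^{1/2}$ with $\|z\|_2^2\leq\tau Z(t)$, and
\[
\|X^{\frac12}-z\|_2^2\leq\tau X-2\tau Z(t+a)+\tau Z(t)\leq2\Delta.
\]
Put $\eta'=\eta/8$. For $0\leq e\leq1$ it follows that
\[
|\tau(e(X-Z(t)))|\leq\Delta+(2\Delta\,\tau(eX))^{\frac12}\leq\eta'\tau(eX)+2\Delta/\eta'.
\]
Hence the positive parts of $\pm(X-Z(t))-\eta'X$ have trace at most $2\Delta/\eta'$.

Choose $O(1/\eta)$ points $a$ in $[\ell/2,\ell]$, including the endpoints, with successive ratios at most $1+\eta'$. Let $E$ be twice the sum of the corresponding positive parts. If $r$ lies between successive points $a<a'$, then $(1+\eta')^{-1}P_{a'}\leq P_r\leq(1+\eta')P_a$. The lemma follows.
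\end{proof}

\begin{lemma}\label{potential}
Let $A_k,B_k,D\in\Sp_+$, where $B_1^2\leq A_1^2\leq B_2^2\leq A_2^2\leq\cdots$ is a finite chain. Write $\widetilde A=(A^2+D^2)^{1/2}$. Then
\[
\sum_k\tau(A_k-B_k)\leq\sum_k\tau(\widetilde A_k-\widetilde B_k)+\tau D.
\]
\end{lemma}

\begin{proof}
If $B^2\leq A^2$, then $\widetilde A^2-\widetilde B^2=A^2-B^2$ and $\widetilde A+\widetilde B\geq A+B$. By (\ref{diff}), $\tau(\widetilde A-\widetilde B)\leq\tau(A-B)$. So $\tau(\widetilde A-A)$ decreases along the chain. It takes values in $[0,\tau D]$, and the lemma follows by summing its decrements.
\end{proof}

Here is the key estimate. Its first two hypotheses alone bound the left-hand side by a multiple of $\tau W$. The point is that the third makes this multiple small.

\begin{proposition}\label{key}
For each $\varepsilon>0$ there is $C_\varepsilon$, depending only on $\varepsilon$, with the following property. Let $\alpha$ run over a finite set, let $s(\alpha)\in2^{\mathbb Z}$, and let $g_\alpha,y_\alpha,W,Y\in\Sp_+$ satisfy
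\[
P_{s(\alpha)}g_\alpha\leq W,\qquad y_\alpha\leq P_{4s(\alpha)}g_\alpha,\qquad y_\alpha\leq Y.
\]
Then
\[
\|\supp_\alpha P_{s(\alpha)}y_\alpha\|_1\leq\varepsilon\,\tau W+C_\varepsilon\,\tau Y.
\]
\end{proposition}

\begin{proof}
Assume $W\neq0$. Let $\eta$ be a small power of $2$ and put $\kappa=\eta^5$. Fix $\beta_\alpha\geq0$ with $\sum\beta_\alpha\leq1$. We will prove
\begin{equation}\label{goal}
\sum_\alpha\tau(\beta_\alpha P_{s(\alpha)}y_\alpha)\lesssim\eta\,\tau W+\eta^{-2}\tau Y
\end{equation}
when the distinct values $s_1>s_2>\cdots$ of $s(\alpha)$ satisfy $s_{k+1}\leq\kappa^3s_k$. This is enough, because any family splits into $15\log_2(1/\eta)$ such families.

Let $\bar\beta_k$ be the sum of the $\beta_\alpha$ with $s(\alpha)=s_k$. Let $\varepsilon_0$ be $\tau W$ divided by the number of indices $\alpha$. We build $Z$ by adding three blocks for each $k=1,2,\dots$, of lengths $s_k$, $\kappa s_k$ and $\kappa^2s_k$. Each choice uses only values $Z(t)$ which later blocks do not change. For the final function $Z$ put
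\[
\Delta_k=\tau\big(Z(\kappa s_k/4)-Z(2s_k)\big),\qquad\text{so that}\quad\sum_k\Delta_k\leq\tau Z(0).
\]
In Steps 1--3 we fix $k$, write $s=s_k$, and consider only the indices with $s(\alpha)=s$.

\medskip
\emph{Step 1: a block whose average dominates $P_{3s}g_\alpha$.}
For $\gamma=(\gamma_\alpha)\subset\M_+$, let $C^\gamma$ be the block of length $s$ with data $(P_sg_\alpha,\gamma_\alpha,2s)$. Put
\[
Z^\gamma=\Big(Z(s)^2+\int_{s/2}^sC^\gamma(r)\,dr\Big)^{\frac12},\qquad\Lambda(\gamma)=\sum_\alpha\tau(\gamma_\alpha P_{3s}g_\alpha).
\]
By (\ref{size}) with $w=2W$, we have $\tau Z^\gamma\leq\tau Z(s)+2(\Lambda(\gamma)\tau W)^{1/2}$. So $\tau Z^\gamma-\Lambda(\gamma)$ is bounded above. Choose $\gamma$ at which it is within $\varepsilon_0$ of its supremum and not less than its value at $0$. Add the block $C^\gamma$. Then $Z^\gamma\leq Z(s/2)$, and
\begin{equation}\label{penalty}
\Lambda(\gamma)\leq\tau(Z^\gamma-Z(s))\leq\Delta_k.
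\end{equation}

Fix $\alpha$ and $0\leq e\leq\frac19$. Let $Z'$ be the value of $Z^\gamma$ when $\gamma_\alpha$ is replaced by $\gamma_\alpha+e$. Put $b=\tau(eP_{3s}g_\alpha)$. Our choice of $\gamma$ gives $\tau(Z'-Z^\gamma)\leq b+\varepsilon_0$. By (\ref{diff}), and (\ref{lower}) with $\lambda=3$,
\begin{align*}
4(b+\varepsilon_0)\geq4\tau(Z'-Z^\gamma)&\geq6b-9\av_s\tau(eP_{2s-r}Z')\\
&\geq6b-14\,\tau(eP_sZ^\gamma)-(b+\varepsilon_0).
\end{align*}
Since $e$ is arbitrary, $\tau(P_{3s}g_\alpha-14P_sZ^\gamma)_+\leq45\varepsilon_0$.

Divide $[s/4,s/2]$ into intervals of length $\kappa s$. One of them, $[t',t'+\kappa s]$, satisfies
\begin{equation}\label{first}
\tau(Z(t')-Z(t'+\kappa s))\leq4\kappa\,\tau(Z(s/4)-Z(s/2))\leq4\kappa\Delta_k.
\end{equation}
We have $Z^\gamma\leq Z(t')$. So Lemma \ref{smooth}, with $\ell=s$ and $\eta=1$, gives $F_k\in\Sp_+$ such that
\begin{equation}\label{dom1}
P_{3s}g_\alpha\lesssim Z(t')+F_k\ \text{ for all }\alpha,\qquad\sum_k\tau F_k\lesssim\tau Z(0)+\tau W.
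\end{equation}

\emph{Step 2: a block which absorbs $F_k$.}
Add the block of length $\kappa s$ with data $(c_0F_k,1,\kappa s)$. Here $c_0$ is a small absolute constant, fixed in Step 4. As before, choose $t''\in[\kappa s/4,\kappa s/2]$ with
\begin{equation}\label{second}
\tau(Z(t'')-Z(t''+\kappa^2s))\leq4\kappa\Delta_k,
\end{equation}
and put $B_k=Z(t'')$. The square is operator convex and the square root is operator monotone. Hence $c_0\av_{\kappa s}P_rF_k\leq\sqrt2B_k$.

Apply $\av_{\kappa s}P_r$ to (\ref{dom1}), and use Lemma \ref{smooth} together with (\ref{first}). We obtain
\begin{equation}\label{dom2}
y_\alpha\leq P_{4s}g_\alpha\lesssim c_0^{-1}B_k+E_k',\qquad\tau E_k'\lesssim\kappa\Delta_k.
\end{equation}

\emph{Step 3: a block which records $\bar\beta_k$.}
Add the block of length $\kappa^2s$ with data $(B_k,2\eta\bar\beta_k,s)$. For $\kappa^2s/2\leq r\leq\kappa^2s$ write
\[
X_r=P_rB_k,\qquad\nu_r=P_{s-r}\bar\beta_k,\qquad m_k=\tau(\nu_rX_r)=\tau(\bar\beta_kP_sB_k).
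\]
Define $A_k\geq0$ by
\[
A_k^2=B_k^2+\eta\av_{\kappa^2s}X_r\nu_rX_r.
\]
Then $B_k^2\leq A_k^2\leq Z(\kappa^2s/2)^2\leq B_{k+1}^2$. By Lemma \ref{smooth} and (\ref{second}), there is $E_k\geq E_k'$ in $\Sp_+$ with
\begin{equation}\label{close}
(1-\eta)B_k-E_k\leq X_r\leq(1+\eta)B_k+E_k,\qquad\tau E_k\lesssim\eta^3\Delta_k.
\end{equation}
This completes the construction.

\medskip
\emph{Step 4: $\tau Z(0)\lesssim\tau W$.}
Apply Lemma \ref{smooth} with $t=\ell=s_k$. It gives
\[
m_k\leq\tau(\bar\beta_kP_{s_k}Z(s_k))+\Delta_k\lesssim\tau(\bar\beta_kZ(0))+\Delta_k.
\]
Hence $m=\sum m_k\lesssim\tau Z(0)$.

Write $Z(0)^2=Z_1^2+Z_2^2+Z_3^2$, according to the step in which a block was added. By (\ref{size}) and (\ref{penalty}), $\tau Z_1\lesssim(\tau W\,\tau Z(0))^{1/2}$. By (\ref{single}) and (\ref{dom1}), $\tau Z_2\lesssim c_0(\tau Z(0)+\tau W)$.

For $Z_3$, apply Lemma \ref{smooth} at $t''$ with $\ell=2^{-j}\kappa^2s_k$, $j\geq0$. It gives $P_rB_k\leq2Z(0)+E_{k,j}$ for $\ell/2\leq r\leq\ell$, with $\tau E_{k,j}\lesssim\Delta_k$. So (\ref{size}) applies with $w=2Z(0)+\sum_{k,j}2^{-j/2}E_{k,j}$, and
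\[
\tau Z_3\lesssim(\eta\,m\,\tau Z(0))^{\frac12}\lesssim\eta^{\frac12}\tau Z(0).
\]
The implied constants in this step do not depend on $c_0$ or $\eta$, and $\tau Z(0)$ is finite. Fix $c_0$ small enough and take $\eta$ small. Then $\tau Z(0)\lesssim\tau W$, and so $m\lesssim\tau W$.

\medskip
\emph{Step 5: conclusion.}
Put
\[
E=\sum_kE_k,\qquad Y'=Y+E,\qquad D=\eta^{-1}(Y'+E).
\]
Thus $\tau E\lesssim\eta^3\tau W$. By (\ref{dom2}) and (\ref{close}), $y_\alpha\lesssim X_r+E_k$ when $s(\alpha)=s_k$. Also $y_\alpha\leq Y$. So for any decomposition $\xi=\xi_1+\xi_2$,
\[
\langle y_\alpha\xi,\xi\rangle\lesssim\langle X_r\xi_1,\xi_1\rangle+\langle(Y+E_k)\xi_2,\xi_2\rangle+\langle E_k\xi,\xi\rangle.
\]
By (\ref{par}), $y_\alpha\lesssim(X_r:Y')+E_k$. Since $P_{s_k}\leq2P_{s_k-r}$, we get
\begin{equation}\label{reduce}
\sum_\alpha\tau(\beta_\alpha P_{s(\alpha)}y_\alpha)\lesssim d+\tau E,\qquad d=\sum_k\av_{\kappa^2s_k}\tau\big(\nu_r(X_r:Y')\big).
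\end{equation}

To bound $d$, we estimate $a=\sum\tau(A_k-B_k)$ from both sides. In the notation of Lemma \ref{potential}, $\widetilde B_k\geq B_k$ and $\widetilde B_k\geq D$. So (\ref{close}) gives
\[
\widetilde A_k\geq\widetilde B_k\geq(1-\eta)B_k+\eta D\geq(1-2\eta)(X_r+Y').
\]
Lemma \ref{potential}, (\ref{diff}) and the first formula in (\ref{par}) now give
\begin{equation}\label{up}
\frac{2a}\eta\leq\frac{m-d}{1-2\eta}+\frac{2\tau D}\eta.
\end{equation}
In particular $a\lesssim\eta m+\tau D$. On the other hand, by (\ref{diff}), (\ref{lower}) with $\lambda=1$, and (\ref{close}),
\begin{equation}\label{down}
\frac{2a}\eta\geq\sum_k\big(2m_k-\av_{\kappa^2s_k}\tau(\nu_rA_k)\big)\geq(1-2\eta)m-2\tau E-a.
\end{equation}
Comparing (\ref{up}) and (\ref{down}), we find
\[
d\lesssim\eta m+\tau E+\eta^{-1}\tau D\lesssim\eta\,\tau W+\eta^{-2}\tau Y.
\]
With (\ref{reduce}), this proves (\ref{goal}).
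\end{proof}

We return to $n$ parameters. The next lemma takes the place of the atomic decomposition.

\begin{lemma}\label{factor}
Let $f\in\A$ and let $F\subset\D$ be finite. There are $g_t\in\Sp_+$ $(t\in F)$ and $W\in\Sp_+$ such that $P_tg_t\leq W$ and
\begin{equation}\label{cost}
\tau W+\sum_{t\in F}q(b_t(f),g_t)\lesssim\|G(f)\|_1.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Theta_F$ be the infimum of the left side of (\ref{cost}) over all such $g_t$ and $W$, and let $\Theta=\sup_F\Theta_F$. Taking $g_t=b_t(f)$ and $W=\sum P_tg_t$, we see from (\ref{test}) that $\Theta<\infty$. We may assume $\Theta>0$.

Fix $F$, and choose $g_t,W$ for which the left side of (\ref{cost}) is at most $2\Theta$. Put
\[
Y=\Big(\sum_{t\in F}b_{8t}(f)^2\Big)^{\frac12},\qquad y_t=(P_{4t}g_t):Y.
\]
Then $\tau Y\leq\|G(f)\|_1$. By (\ref{shift}),
\begin{equation}\label{newq}
\sum_{t\in F}q(b_{8t}(f),y_t)\lesssim\Theta+\|G(f)\|_1.
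\end{equation}

Define $y_t^0=y_t$, $y^i_t=P^i_{t_i}y_t^{i-1}$ and $\mu_i=\|\supp_{t\in F}y^i_t\|_1$. By (\ref{mono}), $y_t^{i-1}\leq2^nP_{4t}g_t$. Apply Proposition \ref{key} to $P^i$, with
\[
\alpha=t,\qquad s(\alpha)=t_i,\qquad y_\alpha=y_t^{i-1},\qquad g_\alpha=2^n\prod_{j\neq i}P^j_{4t_j}g_t,
\]
and with $8^nW$ in place of $W$. It gives
\[
\mu_i\leq8^n\varepsilon_i\,\tau W+C_{\varepsilon_i}\mu_{i-1}\qquad\text{for any }\varepsilon_i>0.
\]
Choose first $\varepsilon_n$, then $\varepsilon_{n-1}$, and so on. Since $\mu_0\leq\tau Y$, we get $\mu_n\leq\varepsilon\Theta+C_{\varepsilon,n}\|G(f)\|_1$ for any prescribed $\varepsilon>0$.

Now $P_{8t}y_t\leq8^ny^n_t$. Use $\lambda y_t$ as the weight at the index $8t$, and optimize in $\lambda>0$. By (\ref{newq}),
\[
\Theta_{8F}^2\lesssim\big(\varepsilon\Theta+C_{\varepsilon,n}\|G(f)\|_1\big)\big(\Theta+\|G(f)\|_1\big).
\]
Take the supremum over $F$ and choose $\varepsilon$ small. This gives $\Theta\lesssim\|G(f)\|_1$.
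\end{proof}

\noindent\textbf{Proof of Theorem \ref{A}.}
Let $\|\varphi\|_{\BMO(\Pt)}\leq1$. By definition, $Q_{t+s}\varphi=\prod(1+s_i/t_i)\,P_sQ_t\varphi$. Hence $|Q_{4s}\varphi|^2\lesssim P_t|Q_t\varphi|^2$ for $t\in R_s$. Testing the BMO condition with $g_t=1_{R_s}(t)g$ shows that $\sup_s\|Q_s\varphi\|_\infty\lesssim1$. It follows that $\|P^i_rQ_s\varphi\|_\infty\to0$ as $r\to\infty$.

Put $V^i_r=P^i_r-r\partial_rP^i_r$. These operators are uniformly bounded and tend to the identity strongly on $L_1$ as $r\to0$. Each is a uniformly bounded operator times $P^i_{r/2}$. Moreover
\[
\int_{[a,b]^n}Q_vQ_{4v}\frac{dv}v=\Big(\frac4{25}\Big)^n\prod_i(V^i_{5a}-V^i_{5b}).
\]
For $f=Q_sx$ we have $\tau(Q_{4v}f\,(Q_v\varphi)^*)=\tau(Q_vQ_{4v}x\,(Q_s\varphi)^*)$. Therefore, for all $f\in\A$,
\[
\langle f,\varphi\rangle=\Big(\frac{25}4\Big)^n\lim_{a\to0,\,b\to\infty}\int_{[a,b]^n}\tau\big(Q_{4v}f\,(Q_v\varphi)^*\big)\frac{dv}v.
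\]
Cover $[a,b]^n$ by finitely many boxes $R_t$, $t\in F\subset\D$, and take $g_t,W$ from Lemma \ref{factor}. For $v\in R_t$ we have $P_vg_t\leq2^nW$. By (\ref{CS}), the square of the modulus of the integral is at most
\[
\Big(\sum_{t\in F}\int_{R_t}q(Q_{4v}f,P_vg_t)\frac{dv}v\Big)\Big(\sum_{t\in F}\int_{R_t}\tau(|Q_v\varphi|^2P_vg_t)\frac{dv}v\Big).
\]
By (\ref{shift}) the first factor is $\lesssim\sum q(b_t(f),g_t)$. The second is at most $2^n\tau W$. So $|\langle f,\varphi\rangle|\lesssim\|G(f)\|_1$.

Conversely, let $\varphi\in H_1(\Pt)^*$ have norm at most $1$. Let $w_t=P_tg_t\leq Z$ with $\tau Z\leq1$. Put
\[
a_t=(Q_t\varphi)w_t,\qquad f=\int Q_ta_t\frac{dt}t,\qquad J=\int\tau(|Q_t\varphi|^2w_t)\frac{dt}t<\infty.
\]
By (\ref{test}) and the norm continuity of $P_t$, the integrand of $f$ is piecewise continuous in $H_1(\Pt)$. Thus $J=\langle f,\varphi\rangle\leq\|G(f)\|_1$.

We have $q(a_t,w_t)\leq\tau(|Q_t\varphi|^2w_t)$ and $P_{(s+t)/2}w_t\lesssim\prod(1+s_i/t_i)\,Z$. So (\ref{QQ}) gives
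\[
q(Q_sf,Z)^{\frac12}\lesssim\int\prod_i\frac{s_i/t_i}{(1+s_i/t_i)^{3/2}}\ \tau(|Q_t\varphi|^2w_t)^{\frac12}\frac{dt}t.
\]
The kernel is integrable on the multiplicative group $\R_+^n$. By Young's inequality, $\int q(Q_sf,Z)\frac{ds}s\lesssim J$. Then (\ref{CS}) gives $\|G(f)\|_1\lesssim J^{1/2}$, and so $J\lesssim1$. \qed

\begin{example}
Let $\M=L_\infty(\R^{d_1}\times\dots\times\R^{d_n})\,\overline\otimes\,\mathcal N$, with the heat semigroups of the $n$ factors. Theorem \ref{A} is then an operator-valued Chang-Fefferman theorem. Its constants depend neither on $\mathcal N$ nor on the dimensions $d_i$. The theorem applies in the same way to the coordinate heat semigroups of a quantum torus.
\end{example}

\begin{example}
Let $\psi_1,\dots,\psi_n$ be real, symmetric, conditionally negative functions on a discrete group, vanishing at the identity. The semigroups $T^i_r\lambda_g=e^{-r\psi_i(g)}\lambda_g$ on the group von Neumann algebra are standard and commute, so Theorem \ref{A} applies. On the free group with generators $a_1,\dots,a_n$, one may let $\psi_i(g)$ count the letters $a_i^{\pm1}$ in the reduced word $g$. Here the parameters do not come from tensor factors, and the cocycles are infinite dimensional.
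\end{example}

\section{Proof of Theorem 0.2}

In this section $\M=L_\infty(\Omega,\mu)$ and $\langle f,g\rangle=\int fg\,d\mu$. We may assume that all functions are real. Since $t\mapsto P_tf$ is smooth in $L_1$, it has a version which is smooth in $t$ at almost every point. The same holds for Bochner integrable $f$. We always use these versions.

\subsection{The estimate of the maximal function}

We begin with one semigroup. Fix $t_0>0$ and an integer $K$. Put $t_k=2^kt_0$ and $x_k=P_{t_k}$, so that $x_{k+1}=x_k^2$.

Call a sequence of nonnegative functions $(\nu_k)_{k=0}^K$ \emph{Carleson} if its potential, defined by $M_0=\nu_0$ and $M_{k+1}=x_kM_k+\nu_{k+1}$, satisfies $M_k\leq1$. For $D_k\in L_1^+$, let $\K(D)$ be the supremum of $\sum_k\langle D_k,\nu_k\rangle$ over Carleson sequences. It is finite.

\begin{lemma}\label{parts}
Let $D_0,\dots,D_K\in L_1$ and $m=\|D_K\|_1+\sum_{k<K}\|x_kD_k-D_{k+1}\|_1$.

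(i) For each Carleson sequence $\nu$ there are functions $r_k$ with $|r_k|\lesssim1$ such that
\[
\sum_k\langle D_k,\nu_k\rangle=\sum_{k<K}\langle D_k-D_{k+1},r_k\rangle+O(m),
\]
and $\sum_{k<K}\langle W_{k+1},r_k^2\rangle\lesssim\K(W)$ for every sequence $W_k\in L_1^+$.

(ii) If $D_k\geq0$, then
\[
\|\max_kD_k\|_1\lesssim\K(D)\lesssim\|D_0\|_1+\sum_{k<K}\|(D_{k+1}-x_kD_k)_+\|_1+\sum_{k<K}\big\|\sqrt{D_k}-\sqrt{D_{k+1}}\big\|_2^2.
\]
\end{lemma}

\begin{proof}
(i) Put $\rho(x)=4x-3x^2$ and $\sigma(x)=x(1-x)(4+5x+6x^2+3x^3)$. Then
\[
\rho(x)-x^2\rho(x^2)=(1-x)\sigma(x),\qquad1-\rho(x)=(1-x)(1-3x).
\]
Let $a_k=\langle D_k,\rho(x_k)M_k\rangle$. Up to an error $O(\|x_kD_k-D_{k+1}\|_1)$,
\[
a_{k+1}=\langle D_k,x_k^2\rho(x_k^2)M_k\rangle+\langle D_{k+1},\rho(x_{k+1})\nu_{k+1}\rangle.
\]
Summing $a_{k+1}-a_k$ gives the asserted identity with
\[
r_k=\sigma(x_k)M_k+(1-3x_k)\nu_k.
\]

We have $\sigma(0)=\sigma(1)=0$ and $x_k^j\leq jx_k$. Hence $|\sigma(x_k)M_k|^2\lesssim x_k|M_k-c|^2$ for every constant $c$. Minimizing over rational $c$ at each point, we get
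\[
r_k^2\lesssim V_{k+1}+\nu_k+x_k\nu_k,\qquad V_{k+1}=x_k(M_k^2)-(x_kM_k)^2.
\]
Regard each of the three terms as the $(k+1)$-st entry of a sequence. The potentials of the last two sequences at $k+1$ are at most $2M_k$ and $x_kM_k$. For the first, note that $M_k'=2M_k-M_k^2$ lies in $[0,1]$ and $M'_{k+1}\geq x_kM_k'+V_{k+1}$. So all three potentials are at most $2$, which proves (i).

(ii) If $\sum\nu_k\leq1$, then $M_k=\sum_{j\leq k}P_{t_k-t_j}\nu_j\leq3$ by (\ref{mono}). This gives the first inequality. Since $x_k$ preserves integrals,
\begin{equation}\label{TV}
m=\|D_0\|_1+2\sum_{k<K}\|(D_{k+1}-x_kD_k)_+\|_1.
\end{equation}
Put $d_k=|\sqrt{D_k}-\sqrt{D_{k+1}}|$. Then $|D_k-D_{k+1}|\leq d_k^2+2d_k\sqrt{D_{k+1}}$. Let $\delta$ be the right side of (ii). By (i) and the Cauchy-Schwarz inequality, $\K(D)\lesssim\delta+(\delta\,\K(D))^{1/2}$.
\end{proof}

\begin{lemma}\label{lattice}
Let $X_\alpha(t)$ $(t\geq0)$ and $c_\alpha(t)$ $(t>0)$ be nonnegative functions on $\Omega$, jointly measurable with $t$ and a parameter $\alpha$ in a sigma-finite measure space. Assume
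\[
X_\alpha(t+h)\leq P_hX_\alpha(t),\qquad c_\alpha(t+h)\leq P_hc_\alpha(t),
\]
and $|X_\alpha(t)-X_\alpha(s)|\leq\int_s^tc_\alpha$ for $0<s<t$. Let $X(t),c(t)$ be the $L_2(d\alpha)$ norms of $X_\alpha(t),c_\alpha(t)$, and put $U=(\int_0^\infty t\,c(t)^2dt)^{1/2}$. Then
\[
\Big\|\Big(\int\sup_{t>0}X_\alpha(t)^2d\alpha\Big)^{\frac12}\Big\|_1\lesssim\|X(0)\|_1+\|U\|_1,\qquad\big\|\sup_{t>0}t\,c(t)\big\|_1\lesssim\|U\|_1.
\]
\end{lemma}

\begin{proof}
Assume that the right sides are finite, and use the convention $0/0=0$. The function $U(t)=(\int_t^\infty(s-t)c(s)^2ds)^{1/2}$ decreases in $t$. By Minkowski's inequality, $U(t+h)\leq P_hU(t)$ and $X(t+h)\leq P_hX(t)$.

Put $U_k=U(t_k/4)$. Then $x_kU_k\geq U_{k+3}$, so Lemma \ref{parts} and (\ref{TV}) give
\begin{equation}\label{U1}
\K((U_k))+\sum_k\|x_kU_k-U_{k+1}\|_1\lesssim\|U\|_1.
\end{equation}
Let $b_{\alpha,k}^2=\int_{t_k}^{2t_k}s\,c_\alpha(s)^2ds$ and $b_k^2=\int b_{\alpha,k}^2d\alpha$. Since $2U_{k+1}^2\geq\sum_{j\geq k}b_j^2$,
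\begin{equation}\label{U2}
\sum_kb_k^2/U_{k+1}\lesssim U.
\end{equation}
For $4t_k\leq t\leq8t_k$ we have $t\,c(t)\lesssim x_kb_k\lesssim x_kU_k$. The last function is at most $U+|x_kU_k-U_{k+1}|$. So the second assertion follows from (\ref{U1}) on letting $K\to\infty$ and $t_0\to0$.

Put $W_k=X(t_k)+U_k$ and $D_{\alpha,k}=X_\alpha(t_k)^2/W_k$. Let $e_{\alpha,k}=X_\alpha(t_k)/W_k$, so that $\int e_{\alpha,k}^2d\alpha\leq1$. The oscillation of $X_\alpha$ on $[t_k,2t_k]$ is at most $b_{\alpha,k}$. Also $x_kD_{\alpha,k}\geq X_\alpha(t_{k+1})^2/x_kW_k$ by the Cauchy-Schwarz inequality. Therefore
\begin{align*}
(W_{k+1}-x_kW_k)_+&\leq U_{k+1}-U_{k+3},\\
\big|\sqrt{W_k}-\sqrt{W_{k+1}}\big|^2&\leq2b_k^2/U_k+2(U_k-U_{k+1}),\\
(D_{\alpha,k+1}-x_kD_{\alpha,k})_+&\leq e_{\alpha,k+1}^2\,|x_kW_k-W_{k+1}|,\\
\big|\sqrt{D_{\alpha,k}}-\sqrt{D_{\alpha,k+1}}\big|&\leq b_{\alpha,k}/\sqrt{U_k}+(e_{\alpha,k}+e_{\alpha,k+1})\big|\sqrt{W_k}-\sqrt{W_{k+1}}\big|.
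\end{align*}
Apply Lemma \ref{parts}(ii) to $W$ and to each $D_\alpha$, using (\ref{TV}) and (\ref{U2}). We get
\[
\|\max_kW_k\|_1+\int\|\max_kD_{\alpha,k}\|_1\,d\alpha\lesssim\|X(0)\|_1+\|U\|_1.
\]
Since $X_\alpha(t_k)^2=W_kD_{\alpha,k}$, the Cauchy-Schwarz inequality proves the first assertion with $t$ restricted to the points $t_k$. The intermediate values of $t$ add at most $(\sum b_k^2)^{1/2}\leq U$. Finally let $K\to\infty$ and $t_0\to0$.
\end{proof}

We return to $n$ parameters. For $I\subset[n]$, let $P^I$ and $Q^I$ be the products over $i\in I$ of the factors of $P_t$ and $Q_t$. They depend on $t_I=(t_i)_{i\in I}$. Let $\|\cdot\|_I$ be the norm of $L_2(\R_+^I,dt_I/t_I)$. For disjoint $I,J$ put
\[
M_{I,J}(f)=\big\|\sup_{t_J}|Q^IP^Jf|\big\|_I.
\]
For $i\notin I\cup J$, apply Lemma \ref{lattice} to $P^i$, with $\alpha=t_I$ and
\[
X_\alpha(t)=\sup_{t_J}|Q^IP^JP^i_tf|,\qquad c_\alpha(t)=\sup_{t_J}|Q^IP^J\partial_tP^i_tf|.
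\]
It gives $\|M_{I,J\cup\{i\}}(f)\|_1\lesssim\|M_{I,J}(f)\|_1+\|M_{I\cup\{i\},J}(f)\|_1$. By induction on $|J|$,
\begin{equation}\label{mixed}
\|M_{I,J}(f)\|_1\lesssim\sum_{I'\subset I\cup J}\|G_{I'}(f)\|_1.
\end{equation}
In particular $\|N(f)\|_1\lesssim\sum_I\|G_I(f)\|_1$.

Next we show that, under the cancellation hypothesis of Theorem \ref{B},
\begin{equation}\label{cancel}
\|G_I(f)\|_1\lesssim\|G(f)\|_1\qquad\text{for all }I.
\end{equation}
First let $n=1$. Apply Lemma \ref{parts}(i) with $D_k=P_{t_k}f$ and $\nu=(1_E,0,0,\dots)$, where $E$ is any measurable set. Here $m=\|P_{t_K}f\|_1$. Use (\ref{U1}) and (\ref{U2}) with $c(t)=|\partial_tP_tf|$. Since $|D_k-D_{k+1}|\leq b_k$, we get
\[
\|P_{t_0}f\|_1\lesssim\|P_{t_K}f\|_1+\|G(f)\|_1.
\]
This extends to Hilbert space valued $f$, by applying it to Gaussian combinations of the coordinates and taking expectations. Apply the extension to $P^i$, $i\notin I$, and to $Q^If$ with $t_I$ restricted to a compact box. Let $K\to\infty$, then $t_0\to0$, and then enlarge the box. We obtain $\|G_I(f)\|_1\lesssim\|G_{I\cup\{i\}}(f)\|_1$, which proves (\ref{cancel}).

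\subsection{The estimate of the square function}

The next lemma says that the $L_1$ norm of a vector-valued function controls the motion of the direction of its Poisson integral. It holds in every Banach space.

\begin{lemma}\label{convex}
Let $\B$ be a real Banach space, and let $\phi$ be a $4$-Lipschitz function from its closed unit ball to $[0,1]$. Let $H(\theta,\zeta)\geq0$ be continuous, with $H(\theta,\lambda\zeta)=\lambda^2H(\theta,\zeta)$. Assume that
\[
\frac{d^2}{ds^2}\phi(\theta+s\zeta)\geq H(\theta+s\zeta,\zeta)
\]
in the sense of distributions on every segment in the ball. For $F\in L_1(\Omega;\B)$ put $X_t=\|P_tF\|_\B$ and $\theta_t=P_tF/X_t$. Then
\[
\iint_{X_t>0}X_t\,H(\theta_t,t\partial_t\theta_t)\,\frac{dt}t\,d\mu\leq5\|F\|_{L_1(\Omega;\B)}.
\]
\end{lemma}

\begin{proof}
Put $\Psi(v)=\|v\|(\phi(v/\|v\|)+4)$ and $\Psi(0)=0$. Since $\phi$ is nonnegative and $4$-Lipschitz, $z\mapsto z(\phi(v/z)+4)$ increases for $z\geq\|v\|$. Let $\|v\|=a>0$ and $\|w\|=b>0$. Then
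\begin{align}
\Psi(v)+\Psi(w)-\Psi(v+w)&\geq a\,\phi\Big(\frac va\Big)+b\,\phi\Big(\frac wb\Big)-(a+b)\,\phi\Big(\frac{v+w}{a+b}\Big)\notag\\
&\geq\frac{ab}{2(a+b)}\min_{\theta\in[v/a,\,w/b]}H\Big(\theta,\frac va-\frac wb\Big).\label{gap}
\end{align}
Thus $\Psi$ is sublinear, and hence $5$-Lipschitz. It follows that $\int\Psi(T_rF')\,d\mu\leq\int\Psi(F')\,d\mu$, first for simple $F'$ and then for all $F'\in L_1(\Omega;\B)$.

Let $\omega(t)=\int\Psi(P_tF)\,d\mu$. Fix $t>0$ and take $v=P_{t+h}F$, $w=P_{t-h}F$. From $(\partial_t^2+L)P_t=0$ we get
\[
T_{h^2/2}(v+w)=2P_tF+o(h^2)\quad\text{in }L_1(\Omega;\B).
\]
Hence $\int\Psi(v+w)\,d\mu\geq2\omega(t)-o(h^2)$. By (\ref{gap}) and Fatou's lemma,
\[
\liminf_{h\to0}\frac{\omega(t+h)+\omega(t-h)-2\omega(t)}{h^2}\geq\int X_t\,H(\theta_t,\partial_t\theta_t)\,d\mu.
\]
The integral is over the points where $X_t>0$ and $\partial_tX_t$ exists. This derivative exists almost everywhere, because $X_t$ is locally Lipschitz in $t$.

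A continuous function whose lower symmetric second derivative is everywhere nonnegative is convex. So $\omega$ is convex, bounded and nonnegative. Therefore $\int_0^\infty t\,\omega''(t)\,dt\leq\omega(0)\leq5\|F\|_{L_1(\Omega;\B)}$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{B}.}
By (\ref{mixed}) and (\ref{cancel}), it remains to prove $\|G_I(f)\|_1\lesssim\|N(f)\|_1$ for all $I$. Maximal functions with fewer parameters are dominated by $N(f)$. So by induction we may assume the estimate for $I\neq[n]$.

We first take $f=\prod_i(P^i_a-P^i_{1/a})g$, with $g\in L_1$ and $0<a<1$. Let $k(t,r)=p_{t+a}(r)-p_{t+1/a}(r)$. By (\ref{kernel}), both $\sup_t|k(t,r)|$ and $\|t\partial_tk(t,r)\|_{L_2(dt/t)}$ are at most $C_ar^{-3/2}e^{-a^2/8r}$, which is integrable in $r$. Consequently $\|G(f)\|_1<\infty$. For the same reason, the vector-valued functions used below are Bochner integrable: each is the integral of a vector-valued kernel against $T_r$ applied to a scalar function.

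Write
\[
u=P_tf,\qquad D_i=t_i\partial_{t_i},\qquad u_I=\prod_{i\in I}D_iu,\qquad\hat\imath=[n]\setminus\{i\}.
\]
Thus $G(f)=\|u_{[n]}\|_{[n]}$. From now on, integrals in $t_j$ are taken against $dt_j/t_j$.

\medskip
\emph{Step 1: $D_i$ is almost a multiplication.}
Fix $i$. Let $\B$ be the $\ell_\infty$-sum of the spaces $C_b(\R_+^J;L_2(\R_+^I))$ over all partitions $\hat\imath=I\cup J$. Let $F=(Q^IP^Jf)_I$. By (\ref{mixed}) and the induction hypothesis, $\|F\|_{L_1(\Omega;\B)}\lesssim\|N(f)\|_1$. Put
\[
X_i(t_i)=\|P^i_{t_i}F\|_\B=\max_I\sup_{t_J}\|u_I\|_I,\qquad\xi_i(t_i)=D_iX_i/X_i,
\]
with $\xi_i=0$ where $X_i=0$.

We apply Lemma \ref{convex} to two kinds of functions of $\theta=(\theta_I)_I\in\B$:
\[
\phi(\theta)=\|\theta_{\hat\imath}\|_{\hat\imath}^2\qquad\text{and}\qquad\phi(\theta)=\int_{\R_+^J}\frac{\|\theta_{\hat\imath}\|_I^2}{2-\|\theta_I\|_I^2}.
\]
The second is of a type familiar from Bellman function proofs of Carleson embeddings [NT96]. Both take values in $[0,1]$ and are $4$-Lipschitz on the ball. If $v,w$ are affine functions with values in a Hilbert space and $z=2-|w|^2\in[1,2]$, then
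\[
\Big(\frac{|v|^2}z\Big)''=\frac2z\Big|v'-\frac{z'}zv\Big|^2+\frac{2|v|^2|w'|^2}{z^2}\geq\frac12|v|^2|w'|^2.
\]
So we may take $H=\|\zeta_{\hat\imath}\|_{\hat\imath}^2$ for the first function, and $H=\frac12\int_{\R^J_+}\|\theta_{\hat\imath}\|_I^2\|\zeta_I\|_I^2$ for the second. Define on $\Omega$
\[
E=N(f)+\sum_i\int_{X_i>0}\Big(\frac{\|u_{[n]}-\xi_iu_{\hat\imath}\|_{\hat\imath}^2}{X_i}+\sum_{I\subset\hat\imath}\int_{\R_+^J}\frac{\|u_{\hat\imath}\|_I^2\,\|u_{I\cup\{i\}}-\xi_iu_I\|_I^2}{X_i^3}\Big).
\]
Lemma \ref{convex} gives
\begin{equation}\label{E}
\|E\|_1\lesssim\|N(f)\|_1.
\end{equation}

\emph{Step 2: the set where $X_i$ is small.}
Let $z_i(t_i)$ be the supremum of $\|u_{\hat\imath}\|_{\hat\imath}$ over all values of the $i$-th parameter which are at least $t_i$. Apply Lemma \ref{convex} with
\[
\B=C_b([0,\infty);L_2(\R_+^{\hat\imath})),\qquad F=(P^i_rQ^{\hat\imath}f)_{r\geq0},\qquad\phi(\theta)=\|\theta(0)\|^{\frac32}.
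\]
We may take $H=\frac34(\|\theta(0)\|+\gamma)^{-1/2}\|\zeta(0)\|^2$ and let $\gamma\to0$. It follows that
\[
E_i'=\int_{\|u_{\hat\imath}\|_{\hat\imath}>0}\frac{\|u_{[n]}-u_{\hat\imath}D_iz_i/z_i\|_{\hat\imath}^2}{(\|u_{\hat\imath}\|_{\hat\imath}\,z_i)^{1/2}}
\]
satisfies $\|E_i'\|_1\lesssim\|M_{\hat\imath,\{i\}}(f)\|_1$. Put
\[
Y=\sum_IM_{I,[n]\setminus I}(f)+\sum_i\Big(E_i'+\sup_{t_i}\|u_{[n]}\|_{\hat\imath}\Big).
\]
By (\ref{mixed}), the second assertion of Lemma \ref{lattice} and the induction hypothesis,
\begin{equation}\label{Y}
\|Y\|_1\lesssim\|G(f)\|_1+\|N(f)\|_1.
\end{equation}

Now fix a point of $\Omega$ where $0<Y<\infty$, and normalize so that $Y=1$. Then $X_i\leq1$, $z_i\leq1$ and $\int|D_iX_i|^2\leq1$. For $0<\delta\leq1$ we claim that
\begin{equation}\label{occ}
\int_{X_i\geq\delta}\xi_i^2\leq\delta^{-2},\qquad\int_{X_i<\delta}\|u_{[n]}\|_{\hat\imath}^2\lesssim\delta^{\frac12}.
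\end{equation}
The first estimate is clear. For the second, note that $u_{[n]}$ vanishes for almost every $t_i$ at which $\|u_{\hat\imath}\|_{\hat\imath}=0$. Elsewhere, since $\|u_{[n]}\|_{\hat\imath}\leq1$,
\[
\|u_{[n]}\|_{\hat\imath}^2\leq4\|u_{[n]}-u_{\hat\imath}D_iz_i/z_i\|_{\hat\imath}^2+2\|u_{\hat\imath}\|_{\hat\imath}\,|D_iz_i|/z_i.
\]
On $\{X_i<\delta\}$ we have $\|u_{\hat\imath}\|_{\hat\imath}\leq\min(\delta,z_i)$. So the first term contributes at most $4\delta^{1/2}E_i'$. Since $z_i$ is monotone, the second contributes at most $2\int_0^1(\delta/z)^{1/2}dz$. This proves (\ref{occ}).

\medskip
\emph{Step 3: a pointwise inequality.}
We stay at the same point, with $Y=1$, and show that
\begin{equation}\label{point}
G(f)\lesssim E^{\vartheta},\qquad\vartheta=\frac1{8n+12}.
\end{equation}
Since $G(f)\leq1$, we may assume $0<E<1$. Put
\[
\delta=E^{\frac1{2n+3}},\qquad\lambda=\delta^{-n-1},\qquad I_i=\{i+1,\dots,n\},\qquad\pi_i=\xi_1\cdots\xi_i,
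\]
with $\pi_0=1$. We have the telescoping identity
\begin{equation}\label{tele}
u_{[n]}=\pi_nu+\sum_{i=1}^n\pi_{i-1}\big(u_{I_i\cup\{i\}}-\xi_iu_{I_i}\big).
\end{equation}
Define the following subsets of $\R^n_+$:
\[
\Gamma_0=\{X_j\geq\delta\text{ for all }j\},\qquad\Gamma_i=\{|\pi_{i-1}|\leq\lambda\|u_{\hat\imath}\|_{I_i}\},\qquad\Gamma=\bigcap_{i=0}^n\Gamma_i.
\]
For $i\geq1$, the condition defining $\Gamma_i$ involves only $t_1,\dots,t_i$.

By (\ref{occ}), the integral of $u_{[n]}^2$ outside $\Gamma_0$ is $\lesssim\delta^{1/2}$. By the definition of $E$ and (\ref{occ}),
\[
\int_{\Gamma_0\setminus\Gamma_i}u_{[n]}^2\leq2E+2\int_{\Gamma_0\setminus\Gamma_i}\xi_i^2u_{\hat\imath}^2\leq2E+2\lambda^{-2}\delta^{-2n}.
\]
In the last step we integrated first in $t_{I_i}$ and used $|\xi_i|\,\|u_{\hat\imath}\|_{I_i}\leq|\pi_i|/\lambda$.

On $\Gamma$ we use (\ref{tele}). Since $|u|\leq N(f)\leq E$,
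\[
\int_\Gamma u_{[n]}^2\lesssim\delta^{-2n}E^2+\lambda^2\sum_i\int_\Gamma\|u_{\hat\imath}\|_{I_i}^2\,\big(u_{I_i\cup\{i\}}-\xi_iu_{I_i}\big)^2\leq\delta^{-2n}E^2+\lambda^2E.
\]
By the choice of $\delta$ and $\lambda$, each of these bounds is $\lesssim\delta^{1/2}$. This proves (\ref{point}).

\medskip
Without the normalization, (\ref{point}) reads $G(f)\lesssim Y^{1-\vartheta}E^\vartheta$. By H\"older's inequality, (\ref{E}) and (\ref{Y}),
\[
\|G(f)\|_1\lesssim\big(\|G(f)\|_1+\|N(f)\|_1\big)^{1-\vartheta}\|N(f)\|_1^\vartheta.
\]
Since $\|G(f)\|_1<\infty$, we conclude that $\|G(f)\|_1\lesssim\|N(f)\|_1\leq2^n\|N(g)\|_1$.

Finally let $a\to0$. Then $Q_tf\to Q_tg$ in $L_1$, locally uniformly in $t$. Fatou's lemma gives $\|G(g)\|_1\lesssim\|N(g)\|_1$ for every $g\in L_1$. \qed

\begin{example}
Both theorems apply to any product of stochastically complete weighted manifolds or graphs, with no doubling or curvature assumption. They also apply to products of Ornstein-Uhlenbeck semigroups, which fail one of the regularity conditions of [M12]. The elements of $\A$ satisfy the cancellation hypothesis of Theorem \ref{B}. So on every measure space, $\BMO(\Pt)$ is also the dual of $\A$ for the norm $\|N(f)\|_1$. In particular it contains $L_\infty$, and every balayage $\int P_t\nu_t\,dt$ with $\int|\nu_t|\,dt\in L_\infty$.
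\end{example}

\section*{References}
\begingroup\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

[AT75] W. N. Anderson, G. E. Trapp, Shorted operators II, SIAM J. Appl. Math. 28 (1975), 60--71.

[B79] A. Bernard, Espaces $H^1$ de martingales \`a deux indices. Dualit\'e avec les martingales de type ``BMO'', Bull. Sci. Math. 103 (1979), 297--303.

[Br81] J. Brossard, R\'egularit\'e des martingales \`a deux indices et in\'egalit\'es de normes, in Processus al\'eatoires \`a deux indices, Lecture Notes in Math. 863, Springer, 1981.

[C74] L. Carleson, A counterexample for measures bounded on $H^p$ for the bi-disc, Mittag-Leffler Report No. 7, 1974.

[CF80] S.-Y. A. Chang, R. Fefferman, A continuous version of duality of $H^1$ with BMO on the bidisc, Ann. of Math. 112 (1980), 179--201.

[CDLWY] P. Chen, X. T. Duong, J. Li, L. A. Ward, L. Yan, Product Hardy spaces associated to operators with heat kernel bounds on spaces of homogeneous type, Math. Z. 282 (2016), 1033--1065.

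[DY05] X. T. Duong, L. Yan, Duality of Hardy and BMO spaces associated with operators with heat kernel bounds, J. Amer. Math. Soc. 18 (2005), 943--973.

[FS72] C. Fefferman, E. M. Stein, $H^p$ spaces of several variables, Acta Math. 129 (1972), 137--193.

[GS79] R. F. Gundy, E. M. Stein, $H^p$ theory for the poly-disc, Proc. Nat. Acad. Sci. U.S.A. 76 (1979), 1026--1029.

[HM09] S. Hofmann, S. Mayboroda, Hardy and BMO spaces associated to divergence form elliptic operators, Math. Ann. 344 (2009), 37--116.

[J02] M. Junge, Doob's inequality for non-commutative martingales, J. Reine Angew. Math. 549 (2002), 149--190.

[JM12] M. Junge, T. Mei, BMO spaces associated with semigroups of operators, Math. Ann. 352 (2012), 691--743.

[JX07] M. Junge, Q. Xu, Noncommutative maximal ergodic theorems, J. Amer. Math. Soc. 20 (2007), 385--439.

[LR74] E. H. Lieb, M. B. Ruskai, Some operator inequalities of the Schwarz type, Adv. Math. 12 (1974), 269--273.

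[M07] T. Mei, Operator valued Hardy spaces, Mem. Amer. Math. Soc. 188 (2007), no. 881.

[M08] T. Mei, Tent spaces associated with semigroups of operators, J. Funct. Anal. 255 (2008), 3356--3406.

[M12] T. Mei, An $H_1$-BMO duality theory in the framework of semigroups of operators, arXiv:1204.5082 (version of 2012).

[Me85] K. G. Merryfield, On the area integral, Carleson measures and $H^p$ in the polydisc, Indiana Univ. Math. J. 34 (1985), 663--685.

[NT96] F. Nazarov, S. Treil, The hunt for a Bellman function, Algebra i Analiz 8 (1996), no. 5, 32--162.

[PX97] G. Pisier, Q. Xu, Non-commutative martingale inequalities, Comm. Math. Phys. 189 (1997), 667--698.

[Re25] G. Rey, Merryfield's inequality for multiparameter martingales, arXiv:2506.02974.

[Rz25] M. Rzeszut, One-sided Davis inequality for (F4) filtrations, arXiv:2511.08712.

[St70] E. M. Stein, Topics in Harmonic Analysis Related to the Littlewood-Paley Theory, Princeton Univ. Press, 1970.

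\endgroup
\end{document}
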